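\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\zone}{\{0,1\}}
\newcommand{\adeg}{\widetilde{\deg}}
\newcommand{\OR}{\mathsf{OR}}
\newcommand{\AND}{\mathsf{AND}}
\newcommand{\MAJ}{\mathsf{MAJ}}
\newcommand{\AC}{\mathsf{AC}^0}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator*{\Exp}{\mathbb{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{openq}[theorem]{Open question}

\title{Linear Approximate Degree for Narrow DNFs and Shallow Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

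\begin{abstract}
How large can the approximate degree of a constant-depth circuit be? Lower bounds of $\Omega(n^{1-\delta})$ are known for every constant $\delta>0$, but a linear bound has been out of reach even for circuits of quasipolynomial size. We construct a function on $n$ bits that has approximate degree at least $(1/2-o(1))n$ and is computed by each of the following:
\begin{itemize}
\item a DNF of width $\polylog(n)$;
\item a constant-depth circuit of size $2^{O(\log^{1+\varepsilon}n)}$, for any fixed $\varepsilon>0$;
\item a polynomial-size circuit of depth $O(\log\log\log n)$.
\end{itemize}
It follows that a function with polylogarithmic nondeterministic communication complexity can have linear quantum communication complexity. The case of constant depth and polynomial size together remains open. We reduce it to a lower bound of $n^{1-(\log n)^{-\varepsilon}}$ for some $\varepsilon>0$.

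The proof builds a recursive function with a majority gate between consecutive layers. The layers are scaled so that majorities of \emph{constant} size suffice, and these can be absorbed into the DNF.
\end{abstract}

\section{Introduction}

The \emph{approximate degree} $\adeg(f)$ of a function $f\colon\zone^n\to\zone$ is the least degree of a real polynomial that is within $1/3$ of $f$ on every input. Upper bounds on it give agnostic learning algorithms. Lower bounds on it give lower bounds for quantum query and communication complexity \cite{BBCMW01,She11}, as well as secret sharing schemes \cite{BIVW16}. See \cite{BT22} for a survey.

Parity and majority have approximate degree $\Theta(n)$, the largest possible. Both need constant-depth circuits of size $2^{n^{\Omega(1)}}$. A long line of work asks whether small constant-depth circuits can be equally hard to approximate. Bun and Thaler \cite[Problem 1]{BT17} state the question for $\AC$, the class of polynomial-size constant-depth circuits. The known lower bounds include
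\begin{itemize}
\item $\Omega(\sqrt n)$ for $\OR$ \cite{NS94},
\item $\widetilde\Omega(n^{2/3})$ for element distinctness \cite{AS04} and $\widetilde\Omega(n^{3/4})$ for surjectivity \cite{BKT20},
\item $\Omega(n^{1-\delta})$ for circuits of depth $O(\log(1/\delta))$, and for DNFs of width $(\log n)^{O(\log(1/\delta))}$ \cite{BT17}, and
\item $\Omega(n^{1-\delta})$ for DNFs whose width is a constant depending on $\delta$ \cite{She22}.
\end{itemize}
In the last two results $\delta>0$ is an arbitrary constant. One can also apply the amplification theorem of \cite{BT17} a superconstant number of times. After $O(\log\log n)$ rounds it gives degree $n/\polylog(n)$, at polynomial size and depth $O(\log\log n)$. The corresponding DNF, however, has width $(\log n)^{\Theta(\log\log n)}$, so it is not of quasipolynomial size.

Quasipolynomial size is the relevant regime in query and communication complexity. There, DNFs of polylogarithmic width play the role of $\mathsf{NP}$, and constant-depth circuits of quasipolynomial size play the role of the polynomial hierarchy. To our knowledge, the following form of the question has remained open.
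\begin{quote}
\begin{center}
\emph{Is there a constant-depth circuit of quasipolynomial size, or even a DNF of polylogarithmic width, with approximate degree $\Omega(n)$?}
\end{center}
\end{quote}

\subsection{Our Results}

We answer the question affirmatively.

\begin{theorem}\label{th:main}
For every sufficiently large $n$ there is a function $f\colon\zone^n\to\zone$ with
\[
\adeg(f)\ \ge\ \Bigl(\frac12-O\Bigl(\frac1{\log n}\Bigr)\Bigr)\,n
\]
that is computed by each of the following:
\begin{enumerate}
\item a DNF of width $(\log n)^{O(1)}$;
\item for every fixed $\varepsilon>0$, a circuit of constant depth and size $2^{O(\log^{1+\varepsilon}n)}$;
\item a circuit of polynomial size and depth $O(\log\log\log n)$.
\end{enumerate}
\end{theorem}

The function is obtained by the probabilistic method, and we have not optimized the exponent in the first item. That exponent cannot be less than $1$, because every DNF of width $w$ has approximate degree $O(n^{1-1/(w+1)})$ \cite{Amb07,She20}.\footnote{The constant can be taken independent of $w$. For $w>\log n$ the bound is trivial. Otherwise a quantum walk on $r$-subsets of the variables \cite{MNRS11} finds a satisfied term with $O(r+\sqrt{r/p})$ queries, where $p=((r-w)/n)^w$. Take $r=\lceil n^{w/(w+1)}\rceil$.} Our construction gives a lower bound of the same shape at every width.

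\begin{theorem}\label{th:width}
There is an absolute constant $c>0$ such that, for all $n,w\ge1$, some DNF of width at most $w$ on $n$ variables has approximate degree $\Omega(n^{1-w^{-c}})$. The constant in $\Omega(\cdot)$ is absolute.
\end{theorem}

Theorem~\ref{th:main} does not settle the problem of Bun and Thaler for $\AC$ itself, since its second item has slightly superpolynomial size and its third has slightly superconstant depth. We can show that a much weaker bound would settle it.

\begin{theorem}\label{th:boost}
Suppose that for some $\varepsilon>0$ a family in $\AC$ has approximate degree at least $n^{1-(\log n)^{-\varepsilon}}$ for infinitely many $n$. Then a family in $\AC$ has approximate degree at least $(1/2-o(1))n$ for infinitely many $n$.
\end{theorem}

Theorem~\ref{th:main} also sharpens two separations. In the first, the previous bound was $O(\log n)$ versus $\Omega(n^{1-\delta})$ \cite{She22}. In the second, $C(F)$ denotes certificate complexity, the bound of \cite{BT17} was $C(F)^{2-o(1)}$, and $\adeg(F)\le C(F)^2$ holds for every total function.

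\begin{corollary}\label{cor:cc}
There is a total function $F\colon\zone^n\times\zone^n\to\zone$ with nondeterministic communication complexity $\polylog(n)$ and bounded-error quantum communication complexity $\Omega(n)$, even with prior entanglement.
\end{corollary}

\begin{corollary}\label{cor:cert}
There is a family of total functions $F$ with $C(F)\to\infty$ and $\adeg(F)\ge C(F)^2/\polylog(C(F))$.
\end{corollary}

\subsection{Proof Ideas}

\emph{Majority in the middle.}\\
We start from the approach of Chakraborty, Kayal, Mittal, Paraashar and Saurabh \cite{CKMPS24} to composition, which builds on the primal-dual view of Sherstov \cite{She13}. They replace each input bit $s_i$ of an outer function by a sample from a hard distribution for an inner function. Averaging a polynomial over these samples lowers its degree, but the outer function now sees a noisy copy of $s$. They remove the noise by placing a majority between the two functions. They then show that the majority costs little when one of the functions is recursive.

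Block composition alone cannot raise the ratio of approximate degree to input length, even now that a general composition theorem is available \cite{PP26}. We therefore let the inner functions share their variables. The inner object becomes a \emph{scheme} that encodes $k$ secrets into shares, so that any $\Delta$ shares depend on at most $r$ secrets. Majority in the middle works for schemes as well (Lemma~\ref{lem:maj}). The quantity to be amplified is $L=k/r$, and we are done when $r<1$.

\medskip\noindent
\emph{One layer.}\\
Each secret is hidden in a sparse random string whose $\OR$ is usually the secret. All these strings are stored together in one Bloom filter \cite{Blo70}. The length grows by much less than the privacy improves, and $L$ rises to about $L^{21/20}$. Compressing sparse $\OR$ gadgets recursively is the idea of Bun and Thaler \cite{BT17}. Sherstov \cite{She22} showed how to do it, for a constant number of rounds, while keeping the width constant.

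\medskip\noindent
\emph{Why the majorities are cheap.}\\
We need about $\log\log n$ layers, so each may multiply the width only by an absolute constant. This rules out a majority on $\log n$ bits per layer. We therefore make every parameter of a layer a fixed power of the current $L$, instead of a power of $n$. A decoder of the new layer reads $L^{O(1)}$ outputs of the layers below, and each of these errs with probability $L^{-\Omega(1)}$. A majority of constantly many independent copies then suffices for a union bound. Starting from $L=\polylog(n)$, we obtain degree $n/\polylog(n)$ at width $\polylog(n)$.

\medskip\noindent
\emph{From near-linear to linear, and reducing the depth.}\\
A random linear map with rows of polylogarithmic weight removes the remaining loss in the degree. This is a Gilbert--Varshamov argument, in the spirit of distance amplification for codes \cite{AEL95}. For the depth, note that the logarithms of the fan-ins decrease geometrically from the top layer down. Longer and longer runs of layers can therefore be flattened into single DNFs.

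\section{Notations and Preliminaries}

Logarithms are to base $2$. Circuits have $\AND$ and $\OR$ gates of unbounded fan-in and literals as inputs. The width of a DNF is the largest number of literals in a term. We write $f\circ g$ for block composition, and $\adeg_\varepsilon$ for approximate degree with error $\varepsilon$ in place of $1/3$. A \emph{projection} of a function is obtained by renaming its variables, possibly identifying some of them. Projections increase neither width nor circuit size nor depth.

\begin{defi}[Indistinguishability]
Distributions $\nu_0,\nu_1$ on $\zone^N$ are \emph{$\Delta$-indistinguishable} if they have the same marginal on every set of at most $\Delta$ coordinates. The \emph{advantage} of $f\colon\zone^N\to\zone$ on this pair is $\Exp_{\nu_1}[f]-\Exp_{\nu_0}[f]$.
\end{defi}

\begin{fact}[Duality and error reduction; see \cite{BIVW16,BT22}]\label{fact:dual}
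Let $0<\varepsilon<1/2$ and $\Delta\ge0$. Then $\adeg_\varepsilon(f)>\Delta$ if and only if $f$ has advantage greater than $2\varepsilon$ on some $\Delta$-indistinguishable pair. For constant $\varepsilon$ we have $\adeg_\varepsilon(f)=\Theta(\adeg(f))$.
\end{fact}

\begin{fact}[Chernoff--Hoeffding]\label{fact:chernoff}
Let $X$ be a sum of $N$ independent Bernoulli variables. Then $\Pr[X\ge R]\le2^{-R}$ for $R\ge6\Exp[X]$, and $\Pr[X\le\Exp[X]-\gamma N]\le e^{-2\gamma^2N}$ for $\gamma\ge0$.
\end{fact}

Any function of $O(\log n)$ bits has a DNF of size polynomial in $n$. Hence a parity of $\polylog(n)$ bits, written as a constant-depth tree of parities of $\log n$ bits, has a constant-depth circuit of polynomial size.

The corollaries use two theorems of Sherstov.

\begin{theorem}[\cite{She11}]\label{th:pattern}
For $f\colon\zone^n\to\zone$, let $F(x,y)=f(z_1,\dots,z_n)$ with $z_i=\bigvee_{j=1}^4(x_{ij}\wedge y_{ij})$. The bounded-error quantum communication complexity of $F$ with prior entanglement is at least $\Omega(\adeg(f))-O(1)$.
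\end{theorem}

\begin{theorem}[\cite{She12}]\label{th:full}
If $H\colon\zone^n\to\zone$ has $\adeg(H)=\Omega(n)$, then $\adeg(H\circ g)=\Omega(n\cdot\adeg(g))$ for every Boolean function $g$.
\end{theorem}

\section{Composition with majority in the middle}

\begin{defi}[Scheme]
A \emph{scheme} with $k$ secrets and $N$ shares consists of a random \emph{key} and, for each value of the key, distributions $\mu_s$ on $\zone^N$ for $s\in\zone^k$ and \emph{decoders} $g_1,\dots,g_k\colon\zone^N\to\zone$.
\begin{itemize}
\item It is \emph{$(\Delta,r)$-private} if, for every key and every $S\subseteq[N]$ with $|S|\le\Delta$, there is $I\subseteq[k]$ with $|I|\le r$ such that the marginal of $\mu_s$ on $S$ depends only on $s_I$.
\item It has \emph{error} $\alpha$ if $\Pr[g_i(x)\ne s_i]\le\alpha$ for all $s$ and $i$. The probability is over the key and $x\sim\mu_s$.
\end{itemize}
\end{defi}

The key is public, and privacy holds for each of its values. In the language of \cite{She13,CKMPS24}, privacy implies that the operator $(\mathcal Lp)(s)=\Exp_{x\sim\mu_s}[p(x)]$ takes polynomials of degree at most $\Delta$ to polynomials of degree at most $r$.

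\begin{fact}\label{fact:fix}
Suppose a scheme is $(\Delta,r)$-private with $r<1$ and has error $1/8$. Then, for some key, the decoder $g_1$ has advantage at least $3/4$ on a $\Delta$-indistinguishable pair. In particular $\adeg(g_1)>\Delta$.
\end{fact}
\begin{proof}
For every key, $\mu_{0^k}$ and $\mu_{1^k}$ are $\Delta$-indistinguishable. The advantage of $g_1$ on them is at least $3/4$ on average over the key. Fix a key that attains the average and apply Fact~\ref{fact:dual}.
\end{proof}

The next lemma is the analogue for schemes of the majority lemma of \cite{CKMPS24}.

\begin{lemma}\label{lem:maj}
Let $t$ be odd. Let $\cB$ be a $(\Delta,r)$-private scheme with $K$ secrets, $N$ shares and error $\alpha_\cB$. Let $\cA$ be a $(tr,r')$-private scheme with $k$ secrets, $K$ shares and error $\alpha_\cA$, in which each decoder reads at most $M$ shares. Then there is a $(\Delta,r')$-private scheme $\cA\circ\MAJ_t\circ\cB$ with $k$ secrets, $tN$ shares and error
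\[
\alpha_\cA+M\,2^t\,\alpha_\cB^{(t+1)/2}.
\]
Its decoders are those of $\cA$, with each variable replaced by the majority of $t$ decoders of $\cB$.
\end{lemma}

\begin{proof}
The key consists of a key for $\cA$ and $t$ keys for $\cB$, all independent. Encode $s$ by $\cA$ into $y\in\zone^K$. Then encode $y$ independently by each of the $t$ copies of $\cB$, and output all $tN$ shares. To decode, estimate each $y_v$ by the majority of its $t$ decodings and apply the decoders of $\cA$.

For privacy, fix the key and a set $S$ of at most $\Delta$ shares. The part of $S$ in one copy has a distribution that depends on at most $r$ coordinates of $y$. The copies are independent given $y$. So the distribution of the shares in $S$, given $y$, depends only on $y_V$ for a fixed set $V$ with $|V|\le tr$. The distribution of $y_V$ depends on at most $r'$ secrets.

For the error, condition on the key of $\cA$ and on $y$. The $t$ decodings of $y_v$ are independent, and each is wrong with probability at most $\alpha_\cB$. Their majority is therefore wrong with probability at most $2^t\alpha_\cB^{(t+1)/2}$. Take a union bound over the at most $M$ coordinates that the decoder reads, and add the error of $\cA$.
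\end{proof}

\section{Near-linear approximate degree by recursion}

We first state the technical lemma that supplies one layer. We then run the recursion, and prove the lemma in Section~\ref{sec:layer}.

\begin{lemma}\label{lem:layer}
Let $u$ be a sufficiently large integer, let $k\ge1$ be an integer, and put $K=u^4k$. Suppose that $\log K\le u$ and $1\le\rho\le K/(40u^{19})$. Then there is a $(\rho,\rho/u^6)$-private scheme with $k$ secrets, $K$ shares and error $8/u$, whose decoders are projections of $\OR_{u^{19}}\circ\AND_{20}$.
\end{lemma}

Let $n$ and $L_0$ be powers of two, with $n$ sufficiently large and $(2\log n)^{20}\le L_0\le n$. For $j\ge0$, let $u_j$ be the largest power of two with $u_j^{20}\le L_j$, and define
\[
L_{j+1}=u_jL_j,\qquad k_j=n\,(L_0/L_j)^4,\qquad r_j=k_j/L_j,\qquad
\Phi_j=\OR_{u_j^{19}}\circ\AND_{20}\circ\MAJ_{107}.
\]
Thus $k_{j+1}=k_j/u_j^4$, $r_{j+1}=r_j/u_j^5$ and $u_j\ge\log n$. Let $J$ be the least index with $r_J<1$.

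\begin{proposition}\label{prop:rec}
For each $0\le j\le J$ there is an $(n/L_0,\,r_j)$-private scheme $\cS_j$ with $k_j$ secrets, $107^jn$ shares and error $L_j^{-1/50}$. Its decoders are projections of $\Phi_{j-1}\circ\dots\circ\Phi_0$, or single variables if $j=0$.
\end{proposition}

\begin{proof}
In $\cS_0$ the shares equal the secrets. Now let $j<J$ and write $u=u_j$. Since $r_j\ge1$, we have $k_j=r_jL_j\ge r_ju^{20}\ge u^{20}$, so the power of two $k_{j+1}$ is a positive integer.

Apply Lemma~\ref{lem:layer} with $k=k_{j+1}$, $K=k_j$ and $\rho=107r_j$. Its hypotheses hold because $\log K\le\log n\le u$ and $40u^{19}\rho\le u^{20}r_j\le K$. Call the resulting scheme $\cA$, and put
\[
\cS_{j+1}=\cA\circ\MAJ_{107}\circ\cS_j .
\]
By Lemma~\ref{lem:maj}, the number of shares and the decoders are as claimed. So is the privacy, because $107r_j/u^6\le r_{j+1}$.

The error of $\cS_j$ is at most $L_j^{-1/50}\le u^{-2/5}$. Hence the error of $\cS_{j+1}$ is at most
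\[
\frac8u+20u^{19}\cdot2^{107}\cdot u^{-108/5}\ \le\ \frac9u .
\]
Finally $L_{j+1}<(2u)^{20}u\le u^{22}$, so $9/u\le L_{j+1}^{-1/50}$.
\end{proof}

We record the cost of the recursion. Since $\log L_j\ge100$,
\begin{equation}\label{eq:growth}
\log L_{j+1}=\log L_j+\Bigl\lfloor\frac{\log L_j}{20}\Bigr\rfloor\ \ge\ \frac{26}{25}\log L_j .
\end{equation}
Also $L_{J-1}\le k_{J-1}\le n$. With $\tau=\log n/\log L_0$ this gives $(26/25)^{J-1}\le\tau$, and so $2^J\le2\tau^{18}$. The majority of $107$ bits is a monotone DNF of width $54$, so each $\Phi_j$ is a monotone DNF of width $1080$. Widths multiply when monotone DNFs are composed. Applying Fact~\ref{fact:fix} to $\cS_J$ gives the following.

\begin{corollary}\label{cor:core}
Some projection $g$ of $\Phi_{J-1}\circ\dots\circ\Phi_0$ has advantage at least $3/4$ on an $(n/L_0)$-indistinguishable pair. It has $107^Jn\le2^7\tau^{126}n$ variables and a monotone DNF of width $1080^J\le2^{11}\tau^{198}$.
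\end{corollary}

\subsection{Proof of the main technical lemma (Lemma~\ref{lem:layer})}\label{sec:layer}

We need a dual witness for $\OR$ whose strings have small expected weight. Such witnesses are used in \cite{BT17,BKT20}. We give a short construction by moment matching. The reweighting by $1/\theta$ in it is a device used by Wu and Yang \cite{WY19}.

\begin{lemma}\label{lem:moments}
Let $d\ge1$ be an integer, $0<\varepsilon\le1/4$ and $0<\beta\le\varepsilon/(9d^2)$. There are finitely supported distributions $\pi_0,\pi_1$ on $[0,1]$ such that
\begin{enumerate}
\item they have the same moments of orders $0,1,\dots,d$, and their mean is at most $3\beta$;
\item $\Pr_{\theta\sim\pi_0}[\theta\ne0]\le2\varepsilon$, and $\pi_1$ is supported on $[\beta,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $a=\beta/\varepsilon\le1/(9d^2)$. The affine map $\varphi(\theta)=(1+a-2\theta)/(1-a)$ takes $[a,1]$ onto $[-1,1]$. For $0\le j\le d$, let $\xi_j\in[a,1]$ satisfy $\varphi(\xi_j)=\cos(j\pi/d)$. Lagrange interpolation gives reals $c_j$ with
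\[
P(\beta)=\sum_jc_jP(\xi_j)\qquad\text{whenever }\deg P\le d .
\]
Since $\beta<\xi_0<\dots<\xi_d$, the sign of $c_j$ is $(-1)^j$. Let $T_d$ be the Chebyshev polynomial, so that $T_d(\varphi(\xi_j))=(-1)^j$. Taking $P(\theta)=T_d(\varphi(\theta))$ gives
\[
\sum_j|c_j|=T_d(\varphi(\beta))\le T_d\Bigl(\frac{1+a}{1-a}\Bigr)
=\cosh\Bigl(d\ln\frac{1+\sqrt a}{1-\sqrt a}\Bigr)\le\cosh(3d\sqrt a)<2 .
\]

Writing $\delta_\theta$ for a point mass, define
\[
\psi=\delta_\beta-\sum_j\frac{\beta c_j}{\xi_j}\,\delta_{\xi_j}-c_*\delta_0,
\qquad c_*=1-\sum_j\frac{\beta c_j}{\xi_j}.
\]
Then $\psi$ has total mass $0$. For $1\le e\le d$, its $e$-th moment is $\beta(\beta^{e-1}-\sum_jc_j\xi_j^{e-1})=0$. Moreover $\sum_j\beta|c_j|/\xi_j\le2\varepsilon\le1/2$, so $c_*>0$.

The positive and negative parts of $\psi$ have the same mass $Z$, and $Z\ge1$ because of the atom at $\beta$. Let $\pi_1$ be the positive part and $\pi_0$ the negative part, each divided by $Z$. Their moments agree and the second item holds. Their mean is at most $\beta+\beta\sum_j|c_j|\le3\beta$.
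\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:layer}]
Put $d=u^8$ and $m=u^{19}$. Take $\pi_0,\pi_1$ from Lemma~\ref{lem:moments} with $\varepsilon=1/u$ and $\beta=u^{-18}$, so that $\beta m=u$.

\paragraph*{The scheme:}
Secret $i$ owns the $m$ \emph{items} $(i,a)$, $a\in[m]$. A key $h$ gives each item $20$ \emph{addresses} $h(i,a,1),\dots,h(i,a,20)\in[K]$. For now, all addresses are independent and uniform.

To encode $s$, do the following independently for each $i$. Draw $\theta_i\sim\pi_{s_i}$, and make each item of $i$ \emph{active} independently with probability $\theta_i$. Then set $y_v=1$ exactly when $v$ is an address of some active item. The shares are $y\in\zone^K$, and the decoders are
\[
g_i(y)=\bigvee_{a=1}^m\ \bigwedge_{b=1}^{20}y_{h(i,a,b)} .
\]

\paragraph*{Privacy:}
Say that $S\subseteq[K]$ \emph{exposes} $i$ if at least $d$ items of $i$ have an address in $S$. Call $h$ \emph{good} if every set of size at most $\rho$ exposes at most $\rho/u^6$ secrets. It is enough to check sets of size $\lfloor\rho\rfloor$.

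A fixed such set exposes a fixed secret with probability at most
\[
\binom md\Bigl(\frac{20\rho}K\Bigr)^d\le\Bigl(\frac{20m\rho}K\Bigr)^d\le2^{-d},
\]
independently for different secrets. Let $e=\lfloor\rho/u^6\rfloor+1$, so that $\rho<eu^6$. A union bound over the set and over $e$ exposed secrets shows that $h$ fails to be good with probability at most
\[
K^{\rho+e}\,2^{-de}\le2^{e(u^7+u-u^8)}\le\frac12 .
\]
The key of our scheme is $h$ conditioned on being good.

Fix a good key and a set $S$ with $|S|\le\rho$. The string $y_S$ is determined by which of the items with an address in $S$ are active. Items of different secrets are independent. An unexposed secret $i$ has $q<d$ items with an address in $S$, and each activity pattern on them has probability $\Exp[\theta_i^{q'}(1-\theta_i)^{q-q'}]$ for some $q'\le q$. This is the same under $\pi_0$ and $\pi_1$. So the distribution of $y_S$ depends only on the exposed secrets.

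\paragraph*{Error:}
Fix $s$ and $i$, and first let $h$ be unconditioned. The set of active items is independent of $h$. We have $g_i(y)=s_i$ unless one of three events occurs.
\begin{itemize}
\item \emph{Secret $i$ has an active item although $s_i=0$, or has none although $s_i=1$.} The probability is at most $2/u$ in the first case, and at most $(1-\beta)^m\le e^{-u}\le2/u$ in the second.
\item \emph{More than $3u^2k$ items are active.} The expected number is at most $3\beta mk=3uk$, so this has probability at most $1/u$.
\item \emph{At most $3u^2k$ items are active, and an inactive item of $i$ has $y_v=1$ at all its addresses.} Condition on the active items and their addresses. This fixes $y$, which has at most $60u^2k\le K/u$ ones. The addresses of inactive items are still independent and uniform. So the probability is at most $m\,u^{-20}=1/u$.
\end{itemize}
The total is at most $4/u$. Conditioning on a good key at most doubles it.
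\end{proof}

\section{Linear approximate degree and small depth}

\subsection{Two transformations}

The first lemma turns near-linear indistinguishability into linear indistinguishability.

\begin{lemma}\label{lem:linear}
Let $0<\eta<1/2$, $\Delta\ge\ln(1/\eta)$, $M\ge2$ and $N\ge4M/\eta^2$. Let $\nu_0,\nu_1$ be $\Delta$-indistinguishable distributions on $\zone^M$. There are a map $A\colon\zone^{M+N}\to\zone^M$ and a $(1/2-\eta)N$-indistinguishable pair $\nu_0',\nu_1'$ such that $A$ takes $\nu_b'$ to $\nu_b$ for $b\in\zone$. Each output of $A$ is a parity of $O(N\log(1/\eta)/\Delta+\log M)$ inputs.
\end{lemma}

\begin{proof}
Let $B$ be an $M\times N$ matrix over $\mathbb F_2$ whose entries are independently $1$ with probability $p=\ln(1/\eta)/(2\Delta)\le1/2$. For $T\subseteq[M]$, let $B_T$ be the sum of the rows in $T$. If $|T|>\Delta$, the coordinates of $B_T$ are independent, and each is $1$ with probability $(1-(1-2p)^{|T|})/2\ge(1-\eta)/2$. By Fact~\ref{fact:chernoff},
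\[
\Pr\bigl[\,|B_T|\le(1/2-\eta)N\,\bigr]\le e^{-\eta^2N/2}\le e^{-2M}.
\]
By the same fact, a given row has weight at least $6pN+\log(4M)$ with probability at most $1/(4M)$. Since $2^Me^{-2M}+1/4<1$, we can fix $B$ so that none of these events occurs.

Define $A(y,x)=y\oplus Bx$. To sample $\nu_b'$, draw $s\sim\nu_b$ and a uniform $x\in\zone^N$, and output $(s\oplus Bx,\,x)$. Then $A$ takes $\nu_b'$ to $\nu_b$.

Write $\chi_T$ for the parity character of $T$, and identify sets with their indicator vectors. Under $\nu_b'$, the character $\chi_T(y)\chi_U(x)$ has expectation $\Exp_{\nu_b}[\chi_T]$ if $U=B_T$, and $0$ otherwise. If $U=B_T$ and $|T|+|U|\le(1/2-\eta)N$, then $|T|\le\Delta$ by the choice of $B$. So all characters of degree at most $(1/2-\eta)N$ have the same expectation under $\nu_0'$ and $\nu_1'$, which proves the indistinguishability.
\end{proof}

The second lemma reduces the depth of the decoders.

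\begin{lemma}\label{lem:flatten}
In the setting of Proposition~\ref{prop:rec}, let $1\le j\le J$, $\ell\ge\log L_{j-1}$ and $\sigma\ge1080$. Then $\Phi_{j-1}\circ\dots\circ\Phi_0$ has a circuit of size $2^{O(\sigma\ell)}$ and depth $O(\log(2+\log\ell/\log\sigma))$.
\end{lemma}

\begin{proof}
Put $w=1080$. Each $\Phi_i$ is a monotone DNF of width $w$ with $O(u_i^{19})$ terms and inputs, and hence with at most $L_i$ of each. Number the layers $i=0,1,\dots,j-1$ from the top. By \eqref{eq:growth}, a gate in layer $i$ has at most $2^{(25/26)^i\ell}$ terms and inputs. So the formula has at most $2^{26\ell}$ leaves, and every layer satisfies $(26/25)^i\le\ell$. Put $Q_i=\sigma(26/25)^i\le\sigma\ell$.

Divide the layers into runs, from the top down. A run that starts at layer $i$ takes $b=\lfloor\log Q_i/\log w\rfloor\ge1$ layers, or all remaining layers if there are fewer. Expand each subformula that spans this run into a single DNF. A term is specified by choosing a term of the top gate, then a term for each of its at most $w$ inputs, and so on. This makes at most $1+w+\dots+w^{b-1}\le Q_i$ choices. So there are at most $2^{Q_i(25/26)^i\ell}=2^{\sigma\ell}$ terms, and the whole circuit has size $2^{O(\sigma\ell)}$.

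Each run contributes depth two. Since $b\ge\log Q_i/(2\log w)$, the next run starts with $\log Q_{i+b}\ge(1+\gamma)\log Q_i$, where $\gamma=\log(26/25)/(2\log w)$. All values $\log Q_i$ lie between $\log\sigma$ and $\log\sigma+\log\ell$. So the number of runs is $O(\log(2+\log\ell/\log\sigma))$.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $n'$ be the largest power of two that is at most $n/(\log n)^{130}$, and let $L_0$ be the least power of two that is at least $(2\log n)^{20}$. Apply Corollary~\ref{cor:core} to $n'$ and $L_0$. As $\tau\le\log n$, we obtain a function $g$ on $M\le2^7n/(\log n)^4$ variables with a DNF of width $\polylog(n)$. It has advantage at least $3/4$ on a $\Delta$-indistinguishable pair, where $\Delta=n'/L_0\ge n/\polylog(n)$.

Put $\eta=1/\log n$ and $N=n-M$, so that $N\ge4M/\eta^2$. Take $A$ from Lemma~\ref{lem:linear} and define $f(z)=g(A(z))$. Then $f$ has advantage at least $3/4$ on a $(1/2-\eta)N$-indistinguishable pair. By Fact~\ref{fact:dual},
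\[
\adeg(f)>(1/2-\eta)(n-M)=\bigl(1/2-O(1/\log n)\bigr)\,n .
\]

Each output of $A$ is a parity of $\polylog(n)$ bits. So each term of $g$ becomes a function of $\polylog(n)$ bits, which proves the first item. These parities have constant-depth circuits of polynomial size. The other two items therefore follow from Lemma~\ref{lem:flatten} with $\ell=\log n$, taking $\sigma=(\log n)^\varepsilon$ and $\sigma=1080$ respectively.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:width}]
We may assume that $n$ is large. Let $(\log n)^C$ bound the width in Theorem~\ref{th:main}, and put $w_0=4^{420}$ and $c=\min\{1/840,\,1/(2C)\}$. If $w\le w_0$, then $w^{-c}\ge1/2$ and $\OR_n$ suffices. If $w\ge(\log n)^C$, use Theorem~\ref{th:main}.

In the remaining case put $L=n^{w^{-c}}\ge2^{\sqrt{\log n}}$. Let $n'$ and $L_0$ be the largest powers of two that are at most $n/w$ and $L^{1/3}$ respectively, and apply Corollary~\ref{cor:core} to them. Here $2\le\tau\le4w^c$, so
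\[
2^{11}\tau^{198}\le\tau^{210}\le4^{210}\sqrt w\le w .
\]
The resulting function has width at most $w$ and at most $wn'\le n$ variables. Its approximate degree exceeds $n'/L_0\ge n/(2wL^{1/3})\ge n/L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:boost}]
We may assume $\varepsilon<1$. Let $f$ be a member of the given family on $k$ bits, with $k$ large and $\adeg(f)\ge k/\Lambda$, where $\Lambda=2^{(\log k)^{1-\varepsilon}}$. Let $L_0$ be the least power of two that is at least $(4\log k)^{20}$. The sequence $(L_j)$ depends only on $L_0$. Let $j\ge1$ be the first index with $L_j\ge\Lambda^2$, and note that $L_j\le\Lambda^3$.

Put $n=2^{\lceil\log k\rceil}(L_j/L_0)^4\le k^2$. Then $n$ and $L_0$ satisfy the hypotheses of Proposition~\ref{prop:rec}, and we have $k_j=2^{\lceil\log k\rceil}$ and $1\le r_j\le2k/\Lambda^2$. In particular $j<J$. Fix all but $k$ secrets of $\cS_j$ to $0$.

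Let $t$ be the least odd integer that is at least $\log(100k)$. Then $tr_j=o(k/\Lambda)$, so $\adeg_{0.45}(f)>tr_j$. By Fact~\ref{fact:dual}, $f$ has advantage greater than $0.9$ on a $tr_j$-indistinguishable pair. This pair is a $(tr_j,0)$-private scheme $\cA$ with one secret, decoder $f$ and error $0.1$. The error of $\cS_j$ is at most $1/16$. By Lemma~\ref{lem:maj}, the scheme $\cA\circ\MAJ_t\circ\cS_j$ is $(n/L_0,0)$-private and has error at most $0.1+k2^{-t}<1/8$.

This scheme has $M=107^jtn$ shares, and $n/L_0\ge M/\polylog(k)$. Fix its key by Fact~\ref{fact:fix}, and apply Lemma~\ref{lem:linear} with $\eta=1/\log k$ and $N=\lceil4M/\eta^2\rceil$. We obtain a function on $M+N\ge k$ bits with approximate degree at least $(1/2-o(1))(M+N)$.

From the top down, this function consists of $f$, majorities of $O(\log k)$ bits, projections of $\Phi_{j-1}\circ\dots\circ\Phi_0$, and parities of $\polylog(k)$ bits. For the third part, apply Lemma~\ref{lem:flatten} with $\ell=2(\log k)^{1-\varepsilon}$ and $\sigma=(\log k)^\varepsilon$. All four parts then have constant depth and size polynomial in $k$.
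\end{proof}

\subsection{Proofs of the corollaries}

Let $f$ be the function of Theorem~\ref{th:main}, and fix a DNF for it of width $w=\polylog(n)$.

\begin{proof}[Proof of Corollary~\ref{cor:cc}]
Take $F$ from Theorem~\ref{th:pattern}. Each player holds $4n$ bits, and the quantum complexity is $\Omega(n)$. Each term of $f$ becomes a condition on at most $8w$ input bits. A nondeterministic protocol guesses the positions and values of these bits, at cost $O(w\log n)$, and the players check them.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cert}]
We adapt the block encoding of Aaronson, Ben-David and Kothari \cite{ABK16}. Define $H$ on $n$ pairs of bits. Say that the literal $x_i$ holds if pair $i$ is $10$, and that $\neg x_i$ holds if it is $01$. Let $H=1$ when no pair is $00$ and all literals of some term of $f$ hold. Substituting $(x_i,1-x_i)$ for pair $i$ gives $f$, so $\adeg(H)=\Omega(n)$.

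Every input of $H$ has a certificate with at most $w+2$ zeros. If $H=1$, fix a one in each pair, together with the pairs of a satisfied term. If some pair is $00$, fix that pair. Otherwise $H=0$ and every term requires a zero where the input has a one, so it is enough to fix all the ones.

Let $F=H\circ f$. A value $1$ of $f$ is certified by $w$ bits and a value $0$ by $n$ bits. Hence $C(F)\le2nw+(w+2)n$. By Theorem~\ref{th:full}, $\adeg(F)=\Omega(n^2)$.
\end{proof}

\section{Conclusion}

Linear approximate degree is attained by DNFs of polylogarithmic width, and by circuits that miss $\AC$ only slightly in size or in depth. By Theorem~\ref{th:boost}, a positive answer to the following question would solve the problem of Bun and Thaler in its original form.

\begin{openq}
Does $\AC$ contain functions of approximate degree $n^{1-(\log n)^{-\varepsilon}}$ for some $\varepsilon>0$?
\end{openq}

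The least width at which a DNF can have linear approximate degree lies between $\Omega(\log n)$ and $\polylog(n)$.

\begin{openq}
Is there a DNF of width $O(\log n)$ with approximate degree $\Omega(n)$?
\end{openq}

The addresses in Lemma~\ref{lem:layer} and the matrix in Lemma~\ref{lem:linear} are chosen at random, whereas the functions of \cite{BT17,She22} are explicit.

\begin{openq}
Can the function in Theorem~\ref{th:main} be constructed deterministically in polynomial time?
\end{openq}

\end{document}
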